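\documentclass[reqno,tbtags,a4paper,12pt]{amsart}

\usepackage[in]{fullpage}

\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{propos*}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lob}{\mathbb{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Manifolds that are not quotients of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

M.~Gromov~\cite{Gro14} asked whether there is a uniformisation theorem
in all dimensions (see also~\cite{PaPe12}). Given a compact smooth
$n$-dimensional manifold~$X$, can one find a discrete group~$\Gamma$ of
isometries of the hyperbolic space~$\Lob^n$, possibly with torsion, such
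that $\Lob^n/\Gamma$ is homeomorphic to~$X$? This is classical for
surfaces, and Hilden, Lozano, Montesinos and Whitten~\cite{HLMW87}
proved it for closed oriented $3$-manifolds. Four-dimensional examples
can be found in~\cite{Sto25,LiMa26}.

The question is a strong form of the problem of realising cycles by
hyperbolic manifolds. A.~Gaifullin~\cite{Gai08} realised a multiple of
any homology class by a finite covering of one aspherical manifold, the
Tomei manifold, and for $n\le4$ he replaced this manifold by a
hyperbolic one~\cite{Gai13}. Kotschick and L\"oh~\cite{KoLo09}
conjectured that every closed oriented manifold receives a mapping of
non-zero degree from a closed hyperbolic manifold. By Selberg's lemma,
Gromov's question asks for such a mapping that is the projection onto
the quotient by a finite group of isometries. An obstruction is known
for groups generated by reflections: by a theorem of
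E.~Vinberg~\cite{Vin84}, they are never cocompact for $n\ge30$. We
obtain an obstruction that applies to all discrete groups and answers
Gromov's question in the negative. Let $\omega_m$ be the volume of the
unit sphere~$S^m$.

\begin{theorem*}
There exist $n_0$ and $c>0$ with the following property. Suppose
$n\ge n_0$, $\Gamma$ is a discrete group of isometries of\/~$\Lob^n$,
and $X=\Lob^n/\Gamma$ is a compact topological manifold, possibly with
boundary. Put $Y=X$, $m=n$ if $n$ is even, and $Y=\partial X$, $m=n-1$
if $n$ is odd. Then
$$
(1-e^{-cn})\,\frac{2\vol Y}{\omega_m}\le(-1)^{m/2}\chi(Y)\le
(1+e^{-cn})\,\frac{2\vol Y}{\omega_m}.
$$
Moreover, either $|\chi(Y)|\ge e^{cn}$, or $Y$ with its induced path
metric is a hyperbolic manifold whose boundary is empty or totally
geodesic.
\end{theorem*}

Here $\chi$ is the ordinary Euler characteristic, not the orbifold one.
Thus in large dimensions the Gauss--Bonnet formula remains almost true
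when the singularities are ignored.

\begin{cor*}
For all sufficiently large even~$n$, none of the manifolds $S^n$, $T^n$,
$\R P^n$, $\mathbb{C}P^{n/2}$ is homeomorphic to a quotient
of\/~$\Lob^n$ by a discrete group of isometries, and any closed
$n$-dimensional manifold is homeomorphic to~$\Lob^n/\Gamma$ for at most
finitely many conjugacy classes of discrete groups~$\Gamma$. For all
sufficiently large~$n$, even or odd, the closed ball~$D^n$ is not
homeomorphic to such a quotient.
\end{cor*}

Indeed, in each of the listed cases $|\chi(Y)|\le n$ and $Y$ is not
hyperbolic. The finiteness holds because $\chi(X)$ bounds the volume,
and for $n\ge4$ there are only finitely many conjugacy classes of
lattices of bounded covolume~\cite{Wan72}. A compact Coxeter polytope is
a ball, so the last assertion contains Vinberg's theorem, with a worse
bound on the dimension. Asphericity alone gives no such obstruction. The
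Tomei manifold is glued of $2^n$ permutahedra permuted by the
group~$\Z_2^n$ (see~\cite{Tom84,Gai08}), and its quotient by the
orientation-preserving subgroup is~$S^n$.

\medskip

From now on $\Gamma$ is a discrete cocompact group of isometries
of~$\Lob^n$. We use the hyperboloid model $\Lob^n\subset\R^{n,1}$ and
regard isometries as linear operators. A {\it subspace} of~$\Lob^n$ is a
non-empty complete totally geodesic submanifold. For an isometry~$g$ put
$E(g)=\operatorname{im}(g-1)$, so that $E(g)^{\perp}=\ker(g-1)$. The
number $\rk g=\dim E(g)$ will be called the {\it rank} of~$g$. We have
$\rk(h^{-1}g)\le\rk h+\rk g$. If the fixed point set
$\Fix g\subset\Lob^n$ is non-empty, then its codimension is~$\rk g$.

A {\it flat} is a non-empty fixed point set of a subgroup of~$\Gamma$.
In particular, $\Lob^n$ is a flat. For a flat~$F$ we denote
by~$\Gamma_F$ its pointwise stabiliser, which coincides with the
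stabiliser~$\Gamma_x$ for almost all $x\in F$. By~$\Lambda_F$ we denote
the group of isometries of~$F$ induced by the setwise stabiliser of~$F$.
The flats form a locally finite $\Gamma$-invariant family. Hence they
fall into finitely many orbits, and every group~$\Lambda_F$ is discrete
and cocompact. Non-empty intersections of flats are flats, and so are
non-empty fixed point sets of elements of~$\Lambda_F$.

Fix $m\in\{n-1,n\}$. A flat is called {\it admissible} if it lies in an
$m$-dimensional flat. For $m=n$ this is no restriction, and for $m=n-1$
it means that the flat lies in the mirror of a reflection. Put
$$
v_d=\sum_F\vol(F/\Lambda_F),\qquad u_d=v_d/\omega_d,
$$
where the sum is over representatives of the orbits of admissible
$d$-dimensional flats. A point has volume~$1$, and $\omega_0=2$. Thus
$v_d$ is the volume of the image of these flats in~$\Lob^n/\Gamma$. The
Theorem will be deduced from the following estimate.

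\begin{propos*}
For every $r\ge2$ there exist $n_1$ and $b>0$ such that the following
holds. If $n\ge n_1$ and every stabiliser~$\Gamma_x$ is generated by
elements of rank at most~$r$, then
$$
u_d\le e^{-bn(m-d)}u_m\qquad\text{for all } d\le m,\ d\ne1.
$$
\end{propos*}

\begin{proof}[Proof of the Theorem]
We need the following result of C.~Lange~\cite{Lan19}. {\it If
$G\subset O(n)$ is finite and $\R^n/G$ is a topological manifold,
possibly with boundary, then $G=G_0\times P_1\times\dots\times P_k$,
where the factors act in pairwise orthogonal subspaces, $G_0$ is
generated by elements of rank $1$ or~$2$, and each $P_i\subset SO(4)$ is
a binary icosahedral group acting freely on~$S^3$. The boundary is
non-empty if and only if $G$ contains a reflection.} Hence the
Proposition applies with $r=4$. Take $m$ as in the Theorem; then
$\vol Y=v_m$.

Choose a torsion-free normal subgroup $\Gamma_0\subset\Gamma$ of finite
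index, and put $N=\Lob^n/\Gamma_0$ and $G=\Gamma/\Gamma_0$. Then
$\chi(X)=|G|^{-1}\sum_{g\in G}\chi(N^g)$. The components of the fixed
point sets~$N^g$ are closed totally geodesic submanifolds. Let $|G|w_d$
be the sum over~$g$ of the volumes of the $d$-dimensional components
of~$N^g$. The Gauss--Bonnet formula gives
$$
\chi(X)=\sum_{d\text{ even}}(-1)^{d/2}\,\frac{2w_d}{\omega_d}.
$$
Every component of even dimension is the image of an admissible flat.
Indeed, if $n$ is odd and $F=\Fix\gamma$ has even dimension, then
$\gamma$ reverses the orientation, so $\Gamma_F$ contains a reflection
by Lange's theorem. A point $p\in N$ lies in~$N^g$ for $|G_p|$
elements~$g$, and its orbit has $|G|/|G_p|$ points. Therefore
$w_d\le v_d$ for even~$d$. If $n$ is even, then $w_m=v_m$. If $n$ is
odd, then $w_m=v_m/2$ and $\chi(Y)=2\chi(X)$. In both cases, for
large~$n$,
$$
\bigl|(-1)^{m/2}\chi(Y)-2u_m\bigr|\le4\sum_{d<m,\ d\text{ even}}u_d
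\le4u_m\sum_{j\ge1}e^{-2bnj}\le2u_me^{-bn}.
$$
This is the first assertion, with $c=b$.

Suppose that there is an admissible flat of even dimension less
than~$m$, and take such a flat~$F$ of the least dimension~$d$. The fixed
point set of an orientation-preserving element of~$\Lambda_F$ is empty
or is an admissible flat of even dimension. Hence the
orientation-preserving subgroup of~$\Lambda_F$ acts freely on~$F$. The
Euler characteristic of the quotient is a non-zero integer, so
$u_d\ge1/4$. By the Proposition, $u_m\ge e^{2bn}/4$, and
$|\chi(Y)|\ge e^{bn}$ for large~$n$.

Suppose that there is no such flat. If $n$ is even, the stabilisers
contain no non-trivial orientation-preserving elements. Then each of
them is trivial or is generated by one reflection, and $X$ is a
hyperbolic manifold with empty or totally geodesic boundary. Now let $n$
be odd and let $x$ lie in a mirror~$H$. For the generators~$\alpha$
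of~$\Gamma_x$ provided by Lange's theorem, the codimension of
$H\cap\Fix\alpha$ in~$H$ is $0$, $1$, $2$ or~$4$. The last two values
are excluded. Two different hyperplanes of~$H$ cannot occur either,
since they would meet in a flat of codimension~$2$ in~$H$. Thus
$\Gamma_x$ fixes a hyperplane of~$H$ pointwise, and near the image
of~$x$ the space~$X$ is a half-space or a dihedral angle. So
$\partial X$ with its path metric is locally isometric
to~$\Lob^{n-1}$.
\end{proof}

The idea of the proof of the Proposition is as follows. A tube of fixed
radius around a $d$-dimensional flat, taken inside a slightly larger
flat, has volume exponentially large in~$d$ compared with that of its
core. On the other hand, if the radius is small enough in terms of~$r$
alone, then suitably chosen tubes overlap with multiplicity polynomial
in~$n$. Below $C$ denotes positive constants that depend only on~$r$ and
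may change from line to line.

A point $x\in\Lob^n$ determines the Euclidean norm
$|v|_x^2=\langle v,v\rangle+2\langle v,x\rangle^2$ on~$\R^{n,1}$. Let
$\|\cdot\|_x$ be the corresponding operator norm. For an operator~$T$
and an isometry~$g$ we have
\begin{equation}\label{eq_norm}
\|T\|_y\le e^{2\dist(x,y)}\|T\|_x,\qquad
\|g^{\pm1}\|_x=e^{\dist(x,gx)}.
\end{equation}
Since $\Gamma$ is cocompact, each $\gamma\in\Gamma$ is either elliptic
or loxodromic. Let $\Min\gamma$ be its fixed point set in the first case
and its axis in the second. If $z\in\Min\gamma$, then $\gamma$ is a
normal operator with respect to~$|\cdot|_z$, and $\|\gamma-1\|_z$ is the
spectral radius of $\gamma-1$. Consequently,
\begin{equation}\label{eq_min}
\|\gamma-1\|_z\le\|\gamma-1\|_y\qquad\text{for }z\in\Min\gamma,\
y\in\Lob^n.
\end{equation}
Put $\eta_0=1/10$ and
$$
Z_{\eta}(x)=\{\gamma\in\Gamma:\|\gamma-1\|_x<\eta\},\qquad
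S_{\eta}(x)=\{\gamma\in Z_{\eta}(x):\rk\gamma\le2r\}.
$$
These sets are finite. Let $A(x)$ be the group generated
by~$Z_{\eta_0}(x)$. The following form of the Zassenhaus lemma is
standard (cf.~\cite{Mar89}). We include a proof because it is essential
that $\eta_0$ does not depend on~$n$.

\begin{lemma}\label{lem_abelian}
The group $A(x)$ is Abelian.
\end{lemma}

\begin{proof}
For $g,h\in Z_{\eta_0}(x)$ we have
$$
\|ghg^{-1}h^{-1}-1\|_x\le2(1+\eta_0)^2\|g-1\|_x\|h-1\|_x
\le\tfrac14\|h-1\|_x.
$$
By discreteness, all sufficiently long iterated commutators of $g$
and~$h$ are trivial, so $g$ and~$h$ generate a nilpotent group. If this
group is finite, it fixes a point. If it is infinite, it has a central
element of infinite order, and so preserves the oriented axis of this
element. In either case there is a point $z\in\Min g\cap\Min h$.
By~\eqref{eq_min} we may replace $x$ by~$z$ and assume that $g$ is a
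normal operator.

Put $h_0=h$ and $h_{i+1}=gh_ig^{-1}h_i^{-1}$. It suffices to show that
$h_{i+2}=1$ implies $h_{i+1}=1$. If $h_{i+2}=1$, then $g$ commutes with
$h_igh_i^{-1}$. Hence, for every complex eigenspace~$W$ of~$g$, the
space $h_iW$ is spanned by eigenvectors of~$g$. None of them is
orthogonal to~$W$, since $\|h_i-1\|_x<1$. Therefore $h_iW=W$, and $h_i$
commutes with~$g$.
\end{proof}

Let $L(x)$ be the fixed point set of~$A(x)$ if this group is finite, and
the common axis of its loxodromic elements otherwise. The
group~$\Gamma_x$ normalises~$A(x)$. So it preserves~$L(x)$ and fixes the
point of~$L(x)$ nearest to~$x$. Thus
\begin{equation}\label{eq_L}
L(x)\subset\Min\gamma\ \text{ for all }\gamma\in A(x),\qquad
L(x)\cap F\ne\varnothing\ \text{ for all flats }F\ni x.
\end{equation}

If $A(x)$ is finite, split off from~$\R^{n,1}$ the line spanned by a
point of~$L(x)$. Otherwise split off the plane spanned by~$L(x)$.
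Decompose the orthogonal complement into pairwise orthogonal irreducible
representations of~$A(x)$. We obtain an orthogonal decomposition
of~$\R^{n,1}$ into at most $n+1$ non-degenerate linear subspaces of
dimension $1$ or~$2$, which we call {\it blocks}. An element
$\gamma\in A(x)$ acts on a block either trivially or without non-zero
fixed vectors, so $E(\gamma)$ is a sum of blocks. If $\gamma$ is
elliptic, then $E(\gamma)$ determines $\Min\gamma$, and otherwise
$\Min\gamma=L(x)$. Hence
\begin{equation}\label{eq_D}
\#\{\Min\gamma:\gamma\in S_{\eta_0}(x)\}\le D,\qquad D=(n+2)^{2r}+1.
\end{equation}
So far we have used only that $\Gamma$ is discrete and cocompact.
Therefore~\eqref{eq_D} also holds for each group~$\Lambda_F$, with ranks
and norms computed in the linear span of~$F$.

The next lemma is the source of the polynomial bound for overlaps.

\begin{lemma}\label{lem_cover}
There is $\varepsilon>0$, depending only on~$r$ and satisfying
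$e^{4\varepsilon}\le2$, such that for all $x\in\Lob^n$ and
$0<\eta\le\eta_0$ the set
$$
R(x)=\{\alpha\in\Gamma:\rk\alpha\le r,\
\dist(x,\alpha x)\le2\varepsilon\}
$$
can be divided into at most $(n/\eta)^C$ classes so that
$\beta^{-1}\alpha\in S_{\eta}(x)$ whenever $\alpha$ and~$\beta$ are in
the same class.
\end{lemma}

\begin{proof}
Choose $q=q(r)\ge1$ so that among any $q+1$ operators of norm at
most~$2$ on a Euclidean space of dimension at most $2r+1$ some two are
at distance less than~$\eta_0/4$. Put $\varepsilon=(\log2)/(4q)$. Notice
that if a linear subspace~$W$ contains~$x$, then $W^{\perp}$ is also its
orthogonal complement for~$|\cdot|_x$. So distances between isometries
acting trivially on~$W^{\perp}$ can be computed in~$W$. We divide~$R(x)$
in three steps.

{\it Step 1.} Let $U$ be the sum of the spaces~$E(\gamma)$ over
$\gamma\in S_{\eta_0/2}(x)$. It is a sum of blocks. Let
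$\alpha\in R(x)$. For $\gamma\in S_{\eta_0/2}(x)$ we have
$\alpha\gamma\alpha^{-1}\in Z_{\eta_0}(x)$ by~\eqref{eq_norm}, so
$\alpha E(\gamma)$ is also a sum of at most $2r$ blocks.

Write $\alpha|_U:U\to\R^{n,1}$ as a block matrix. A block $P\subset U$
lies in some~$E(\gamma)$, and the entry in row~$P'$ and column~$P$ can
be non-zero only if $P'\subset\alpha E(\gamma)$. In that case $P'$ is
orthogonal to the images of all blocks not contained in~$E(\gamma)$.
Hence every row and every column has at most $2r$ non-zero entries. For
the matrix of $(\alpha-1)|_U$ the same holds with $2r+1$ in place
of~$2r$. If the latter matrix had more than $r(2r+1)^2$ non-zero
columns, we could choose $r+1$ of them with pairwise disjoint supports,
contrary to $\rk\alpha\le r$.

Thus the sum~$E_{\alpha}$ of those blocks of~$U$ on which $\alpha$ is
not the identity has dimension at most~$C$. The space~$\alpha U$ is a
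sum of blocks, and $\alpha E_{\alpha}$ is the orthogonal complement of
$U\cap E_{\alpha}^{\perp}$ in it. So $\alpha E_{\alpha}$ is a sum of
blocks too. Divide~$R(x)$ according to the pair
$(E_{\alpha},\alpha E_{\alpha})$. This gives at most~$n^C$ classes.

{\it Step 2.} Let $\alpha$ and~$\beta$ be in one of these classes, and
put $E=E_{\alpha}=E_{\beta}$ and $\delta=\beta^{-1}\alpha$. Then
$\delta$ preserves $E$, $U$ and~$U^{\perp}$ and acts trivially on
$U\cap E^{\perp}$. Also $\rk\delta\le2r$ and
$\dist(x,\delta x)\le4\varepsilon$. The operators
$1,\delta,\ldots,\delta^q$ and their inverses have norm at most~$2$ and
act trivially on the orthogonal complement of $E(\delta)+\R x$. By the
choice of~$q$, we have $\delta^k\in S_{\eta_0/2}(x)$ for some
$1\le k\le q$. Then $E(\delta^k)\subset U$, that is, $\delta^k$ acts
trivially on~$U^{\perp}$.

So $\delta|_{U^{\perp}}$ has order at most~$q$ and has at most $2r$
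eigenvalues different from~$1$. Let $\pi$ be the orthogonal projection
onto~$U^{\perp}$. The number $\tr((1-\delta)\pi)$ belongs to a finite
set~$T$ depending only on~$r$, and it vanishes if and only if $\alpha$
and~$\beta$ coincide on~$U^{\perp}$. Consider the polynomials
$$
p_{\beta}(Q)=\prod_{t\in T\setminus\{0\}}
\Bigl(\tr\bigl((1-\beta^{-1}Q)\pi\bigr)-t\Bigr)
$$
in the $(n+1)^2$ entries of a matrix~$Q$. We have
$p_{\beta}(\alpha)\ne0$ if and only if
$\alpha|_{U^{\perp}}=\beta|_{U^{\perp}}$. Hence elements of our class
with pairwise distinct restrictions to~$U^{\perp}$ give linearly
independent polynomials. Their degrees are at most~$|T|$, so there are
at most~$n^C$ distinct restrictions. Subdivide the class according to
the restriction to~$U^{\perp}$.

{\it Step 3.} Fix an element~$\beta_0$ of one of the new classes. For
$\alpha$ in this class, the operators $\beta_0^{-1}\alpha$ act trivially
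on~$E^{\perp}$, and they and their inverses have norm at most~$2$. Since
$\dim(E+\R x)\le C$, these operators can be divided into at most
$\eta^{-C}$ sets of diameter less than~$\eta/2$. If $\beta_0^{-1}\alpha$
and $\beta_0^{-1}\beta$ are in the same set, then
$\|\beta^{-1}\alpha-1\|_x<\eta$. Finally,
$\rk(\beta^{-1}\alpha)\le2r$.
\end{proof}

We fix this~$\varepsilon$. The cardinality of~$R(x)$ itself is not
bounded by Lemma~\ref{lem_cover}, since $\Gamma$ may contain rotations
of large order and very short translations. To deal with them, we say
that a point~$x$ of a flat~$F$ is {\it $\eta$-thick in~$F$} if every
element of~$S_{\eta}(x)$ fixes~$F$ pointwise. This condition becomes
weaker as $\eta$ decreases. Define $t>0$ and~$\eta_1$ by
$$
\cosh t=2D,\qquad\eta_1=e^{-2t}\eta_0.
$$
Then $n^{-C}\le\eta_1\le\eta_0/4$. Let $v_d^*$ be defined in the same
way as~$v_d$, with every flat replaced by the set of its $\eta_1$-thick
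points.

\begin{lemma}\label{lem_thick}
If $d\ge2$, then $v_d\le2v_d^*$.
\end{lemma}

\begin{proof}
Let $F$ be a $d$-dimensional flat. For a subspace $L\subset\Lob^n$ not
containing~$F$, let $T_L(\eta)$ be the set of all $x\in F$ such that
$L=\Min\gamma$ for some $\gamma\in S_{\eta}(x)$. Since $d\ge2$, every
point that is not $\eta_1$-thick in~$F$ lies in some~$T_L(\eta_1)$. If
$T_L(\eta_1)$ is non-empty, then by~\eqref{eq_L} the set $L\cap F$ is a
proper subspace of~$F$. Let $k$ be its dimension. Define
$\varphi_L:F\setminus L\to F$ by moving each point a distance~$t$ away
from $L\cap F$ along the perpendicular. This mapping is injective, and
its Jacobian at distance~$s$ from $L\cap F$ is
$$
\left(\frac{\cosh(s+t)}{\cosh s}\right)^{k}
\left(\frac{\sinh(s+t)}{\sinh s}\right)^{d-k-1}
\ge(\cosh t)^{d-1}\ge2D.
$$
By~\eqref{eq_norm}, it takes $T_L(\eta_1)\setminus L$
into~$T_L(\eta_0)$. The family of mappings~$\varphi_L$ is equivariant
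under the setwise stabiliser of~$F$. Let $\Pi$ be a torsion-free
subgroup of finite index in this stabiliser. Using~\eqref{eq_D}, we get
$$
\int_{F/\Pi}\#\{L:x\in T_L(\eta_1)\}\,dx\le
\frac1{2D}\int_{F/\Pi}\#\{L:y\in T_L(\eta_0)\}\,dy\le
\frac12\vol(F/\Pi).
$$
So the $\eta_1$-thick points make up at least half of the volume.
\end{proof}

A tube of fixed radius may have very small volume in the quotient. The
following lemma, which concerns only bounded dimensions, allows us to
widen it in this case.

\begin{lemma}\label{lem_tube}
Suppose $k\le r+1$, $L\ne\Lob^k$ is a point or a line in~$\Lob^k$, and
$\Delta$ is a discrete group of isometries of\/~$\Lob^k$ preserving~$L$.
Let $\Omega$ be the set of all points~$y$ with
$\dist(y,L)\ge\varepsilon/2$ such that either
$\dist(y,L)\le\varepsilon$ or $\|\delta-1\|_y<\eta_0$ for some
$\delta\in\Delta\setminus\{1\}$. Then $\vol(\Omega/\Delta)\ge1/C$.
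\end{lemma}

\begin{proof}
The points at infinity fixed by non-trivial elements of~$\Delta$ form a
set of measure zero, which is empty if $k=1$. Choose a unit speed ray
$y(s)$ that starts on~$L$, is perpendicular to~$L$, and ends outside
this set. The nearest point projection to~$L$ does not increase
distances. So all~$\delta$ with $\|\delta-1\|_{y(s)}<\eta_0/2$ for
some~$s$ move $y(0)$ by a bounded amount, and there are finitely many of
them. For each $\delta\ne1$ we have
$\dist(y(s),\delta y(s))\to\infty$. Hence there is a least
$s\ge3\varepsilon/4$ such that $\|\delta-1\|_{y(s)}\ge\eta_0/2$ for all
$\delta\ne1$.

Let $B$ be the ball of radius~$\varepsilon/4$ with centre~$y(s)$. Either
$s=3\varepsilon/4$, or $\|\delta-1\|_{y(s)}=\eta_0/2$ for some~$\delta$.
In both cases $B\subset\Omega$, in the second case by~\eqref{eq_norm}.
The elements~$\delta$ with $\delta B\cap B\ne\varnothing$ and their
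inverses have norm at most~$2$ at~$y(s)$. So these elements are at
distance at least~$\eta_0/4$ from each other, and their number is at
most~$C$. Thus $\vol(\Omega/\Delta)\ge\vol(B)/C$.
\end{proof}

Let $F'$ be a flat and $y\in F'$. We say that a proper subspace
$L\subset F'$ is {\it visible from~$y$} if one of the following
conditions holds:
\begin{itemize}
\item[(a)] $L=F'\cap\Min\gamma$ for some $\gamma\in S_{\eta_0}(y)$;
\item[(b)] $L=\Min\lambda$ for some $\lambda\in\Lambda_{F'}$ with
$\rk\lambda\le2r$ and $\|\lambda-1\|_y<\eta_0$;
\item[(c)] $y$ is $(\eta_1/2)$-thick in~$F'$, and $L=F'\cap\Fix\alpha$
for some $\alpha\in R(y)$.
\end{itemize}
At most~$n^C$ subspaces are visible from any point. For (a) and~(b) this
is~\eqref{eq_D}. For~(c), apply Lemma~\ref{lem_cover} with
$\eta=\eta_1/2$. By thickness, elements of one class have the same
restriction to~$F'$, and so give the same subspace.

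Let $\Omega(L,F')\subset F'$ be the set of points from which $L$ is
visible, and let $\Lambda(L,F')$ be the setwise stabiliser of~$L$
in~$\Lambda_{F'}$. Integrating the number of visible subspaces, we
obtain
\begin{equation}\label{eq_overlap}
\sum_L\vol\bigl((\Omega(L,F')\cap\Theta')/\Lambda(L,F')\bigr)
\le n^C\vol(\Theta'/\Lambda_{F'})
\end{equation}
for every $\Lambda_{F'}$-invariant measurable set $\Theta'\subset F'$.
The sum is over representatives of the $\Lambda_{F'}$-orbits of
subspaces. Unless otherwise stated, we take $\Theta'=F'$.

Now we use the hypothesis on the stabilisers. We say that a flat~$F'$
{\it covers} a flat~$F$ if $F\varsubsetneq F'$ and no flat lies strictly
between them. In this case $F'\cap\Fix\gamma=F$ for every
$\gamma\in\Gamma_F\setminus\Gamma_{F'}$. Some such element has rank at
most~$r$, and hence $\dim F'\le\dim F+r$. Every admissible flat of
dimension less than~$m$ is covered by an admissible flat. A point
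$x\in F$ is called {\it good for~$F'$} if every
$\gamma\in S_{\eta_1}(x)$ either fixes~$F'$ pointwise or satisfies
$F'\cap\Min\gamma=F$. All points that are $\eta_1$-thick in~$F$ are good
for~$F'$.

\begin{lemma}\label{lem_step}
Suppose $F'$ covers~$F$, $\dim F=d\ge0$, and $\Theta\subset F$ is a
$\Lambda_F$-invariant measurable set of points good for~$F'$. Put
$a=\log\cosh(\varepsilon/2)$. Then
$$
\vol\bigl(\Omega(F,F')/\Lambda(F,F')\bigr)\ge
C^{-1}e^{ad}\vol(\Theta/\Lambda_F).
$$
\end{lemma}

\begin{proof}
Let $K$ be the pointwise stabiliser of~$F$ in~$\Lambda_{F'}$. For
$x\in\Theta$, let $H_x$ be the subspace of~$F'$ through~$x$ that is
orthogonal and complementary to~$F$. Then $\dim H_x\le r$, and $K$ acts
faithfully on~$H_x$. Let $y\in H_x$.

Suppose that $\dist(x,y)\le\varepsilon$. If $y$ is $(\eta_1/2)$-thick
in~$F'$, then $F$ is visible from~$y$ by~(c), since an element of
$\Gamma_F\setminus\Gamma_{F'}$ of rank at most~$r$ belongs to~$R(y)$.
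Otherwise some $\gamma\in S_{\eta_1/2}(y)\subset S_{\eta_1}(x)$ does not
fix~$F'$ pointwise. Since $x$ is good, $F$ is visible from~$y$ by~(a).

Suppose that $\|\kappa-1\|_y<\eta_0$ for some
$\kappa\in K\setminus\{1\}$. This norm is the same whether $\kappa$ is
regarded as an isometry of~$H_x$ or of~$F'$. We have $\Fix\kappa=F$ and
$\rk\kappa\le r$, so $F$ is visible from~$y$ by~(b).

By Lemma~\ref{lem_tube}, the part of $\Omega(F,F')\cap H_x$ at distance
at least~$\varepsilon/2$ from~$x$ has volume at least~$1/C$ modulo~$K$.
The volume element of~$F'$ at $y\in H_x$ is $(\cosh\dist(x,y))^d$ times
the product of the volume elements of $F$ and~$H_x$. It remains to
integrate over a fundamental domain in~$\Theta$ for the group
$\Lambda(F,F')/K$, which is a subgroup of~$\Lambda_F$.
\end{proof}

Let $1\le d<m$. Choose one flat in each orbit of admissible
$d$-dimensional flats, and choose an admissible flat covering it. The
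resulting pairs are pairwise inequivalent under~$\Gamma$. So
Lemma~\ref{lem_step} and~\eqref{eq_overlap} give
\begin{equation}\label{eq_step}
v_d^*\le n^Ce^{-ad}(v_{d+1}+\dots+v_{d+r}).
\end{equation}
Since Lemma~\ref{lem_thick} is not available for $d\le1$, the
zero-dimensional flats need a separate argument.

\begin{lemma}\label{lem_vertex}
If $m\ge2$, then $v_0\le n^C(v_2+\dots+v_{r+1})$.
\end{lemma}

\begin{proof}
Call a line {\it short} if it is the axis of a loxodromic element of
$S_{\eta_0/2}(y)$ for some~$y$. By~\eqref{eq_min}, this element belongs
to $S_{\eta_0/2}(z)$ for every point~$z$ of the line. Choose a point~$x$
in each orbit of admissible zero-dimensional flats, and an admissible
flat~$F$ covering~$\{x\}$. By~\eqref{eq_L}, $x\in L(x)$. We bound the
number of chosen points in each of three cases.

{\it Case 1: $F$ contains a short line~$\ell$ through~$x$.} Then
$\ell=L(x)$, so $\Gamma_x$ preserves~$\ell$. Since $\Gamma_x$ fixes
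only~$x$, one of its elements reverses~$\ell$. The setwise stabiliser
of~$\ell$ therefore induces on~$\ell$ an infinite dihedral group, and
$x$ is in one of its two orbits of centres of reflections. Thus each
orbit of lines arises from at most two chosen points.

Put $F'=F$ if $F\ne\ell$. If $F=\ell$, let $F'$ be an admissible flat
covering~$F$. Then $2\le\dim F'\le r+1$, and no flat lies strictly
between $\ell$ and~$F'$. By~(a) and~\eqref{eq_norm}, $\ell$ is visible
from every point of~$F'$ at distance at most~$\varepsilon$ from~$\ell$.
Suppose that $y\in F'$ and $\|\lambda-1\|_y<\eta_0$ for a non-trivial
$\lambda\in\Lambda(\ell,F')$. Then $-1$ is not an eigenvalue
of~$\lambda$, so $\lambda$ does not reverse~$\ell$. Hence $\lambda$ is
loxodromic with axis~$\ell$, or its fixed point set is a flat that
contains~$\ell$ and differs from~$F'$. In both cases
$\Min\lambda=\ell$. As $\rk\lambda\le r+2\le2r$, the line~$\ell$ is
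visible from~$y$ by~(b). Now Lemma~\ref{lem_tube} gives
$\vol(\Omega(\ell,F')/\Lambda(\ell,F'))\ge1/C$, and the required bound
follows from~\eqref{eq_overlap}.

{\it Case 2: $F$ contains no short line through~$x$, and $\dim F\ge2$.}
Let $\gamma\in S_{\eta_1}(x)$. Then $x\in\Min\gamma$. If $\gamma$ is
loxodromic, its axis is short and so meets~$F$ only at~$x$. If $\gamma$
is elliptic, then $F\cap\Fix\gamma$ is $F$ or~$\{x\}$. Thus $x$ is good
for~$F$, and the bound follows from Lemma~\ref{lem_step}
and~\eqref{eq_overlap}.

{\it Case 3: $F$ is a line that is not short.} Let $I$ be the set of all
$y\in F$ such that $F\cap\Min\gamma=\{x\}$ for some
$\gamma\in S_{\eta_0/2}(y)$. This set is open in~$F$. By~\eqref{eq_min},
all the elements~$\gamma$ involved belong to the finite
set~$S_{\eta_0/2}(x)$. None of them fixes an end of~$F$, so $I$ is
bounded. Put $y_0=x$ if $I$ is empty. Otherwise let $y_0$ be a boundary
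point of~$I$; then there is an element~$\gamma'$ of rank at most~$2r$
with $F\cap\Min\gamma'=\{x\}$ and $\|\gamma'-1\|_{y_0}\le\eta_0/2$. In
both cases $y_0\notin I$, and $x\in L(y_0)$ by~\eqref{eq_L}.

We claim that $y_0$ is $(\eta_0/2)$-thick in~$F$. Indeed, suppose that
$\gamma\in S_{\eta_0/2}(y_0)$ does not fix~$F$ pointwise. The subspace
$\Min\gamma$ contains~$x$ by~\eqref{eq_L}, and it does not contain~$F$,
since $F$ is not short. So $y_0\in I$, a contradiction.

Consequently, all points of~$F$ at distance at most~$\varepsilon$
from~$y_0$ are $\eta_1$-thick in~$F$. The point~$x$ is visible from
them, by~(c) if $I$ is empty and by~(a) otherwise. The group
$\Lambda(\{x\},F)$ has order at most~$2$. Applying~\eqref{eq_overlap} to
the sets of $\eta_1$-thick points of the lines~$F$, we see that at most
$n^Cv_1^*$ chosen points fall under Case~3. It remains to
use~\eqref{eq_step} with $d=1$.
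\end{proof}

\begin{proof}[Proof of the Proposition]
We combine Lemma~\ref{lem_thick}, inequality~\eqref{eq_step},
Lemma~\ref{lem_vertex}, and the inequality
$\omega_{j+1}\le\pi\omega_j$. They show that for every $d<m$, $d\ne1$,
there is $d'\ne1$ such that $d<d'\le\min(d+r+1,m)$ and
$u_d\le n^Ce^{-ad}u_{d'}$. Iterating, we get a sequence
$d=d_0<d_1<\dots<d_s=m$ with $d_{i+1}-d_i\le r+1$ and
$$
u_d\le\exp\bigl(Cs\log n-a(d_0+\dots+d_{s-1})\bigr)\,u_m.
$$
Here $s\le m-d$ and
$$
(r+1)\sum_{i<s}d_i\ge\sum_{i<s}d_i(d_{i+1}-d_i)\ge
\int_d^m(\tau-r-1)\,d\tau\ge(m-d)\Bigl(\frac m2-r-1\Bigr).
$$
Hence the Proposition holds with $b=a/(4r+4)$ for all sufficiently
large~$n$.
\end{proof}

The Proposition gives more when $X=\Lob^n/\Gamma$ is a closed oriented
manifold of non-zero signature. In the notation of the proof of the
Theorem, the components of the sets~$N^g$ have vanishing Pontryagin
forms and flat normal bundles. So only isolated fixed points contribute
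to the $G$-signature formula~\cite{AtSi68}. Therefore $v_0\ge1$, and
$|\chi(X)|\ge e^{bn^2}/2$ for large~$n$. All our constants are
effective, but we have not computed them. The Theorem says nothing about
closed manifolds of odd dimension; in particular, we do not know whether
spheres of large odd dimension are quotients of hyperbolic space. Nor
does it obstruct arbitrary mappings of non-zero degree from hyperbolic
manifolds.

Vinberg's proof~\cite{Vin84} rests on the combinatorics of the
fundamental polytope, which the argument above does not use. Volume and
thin part arguments were applied to reflection groups of a fixed
dimension by Fisher and Hurtado~\cite{FiHu23} and by
Raimbault~\cite{Rai22}. Samet~\cite{Sam14} bounded the number of
singular strata of a locally symmetric orbifold linearly in its volume,
with a constant depending on the symmetric space; the point of the
Proposition is that its constants tend to zero as the dimension grows.
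Emery~\cite{Eme14} used volume formulae to exclude Euler characteristic
two for compact orientable arithmetic hyperbolic manifolds of dimension
greater than four. The proof of Lemma~\ref{lem_abelian} follows the
classical arguments of Frobenius and Zassenhaus. The polynomials in
Lemma~\ref{lem_cover} are borrowed from the bounds for sets with few
distances in~\cite{Koo76,DGS77}.

\end{document}
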